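# Quasi-BPS categories of commuting stacks: a generalized Springer correspondence and dg Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the quasi-BPS category of the commuting stack of every complex reductive group. It is a sum of blocks indexed by Lusztig's cuspidal data, and each block is Koszul dual to an explicit finite-dimensional dg Hecke algebra. For $GL_m$ these categories are the building blocks of the categorical Donaldson–Thomas theory of $\mathbb C^3$. We deduce their $\chi$-independence and the integral K-theoretic McKay correspondence expected by Pădurariu and Toda. The categorical McKay correspondence for $(\mathbb C^3)^n/\mathfrak S_n$ holds for $n\le2$. For $n\ge3$ it fails, and must be corrected by an $A_\infty$ operation $m_6$.

## 1. Introduction

Let $G$ be a connected complex reductive group with maximal torus $T$, Borel subgroup $B$ and Weyl group $W_G$. Fix an invariant form on $\mathfrak g$ that is positive definite on cocharacters. Let $\mathcal C_G$ be the derived stack of commuting pairs in $\mathfrak g$ modulo $G$. Koszul duality identifies $D^b\mathrm{Coh}(\mathcal C_G)$ with the category $\mathrm{MF}_G$ of $G$-equivariant graded matrix factorizations of
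$$f(x,y,z)=\langle[z,x],y\rangle\quad\text{on }\mathfrak g^3 .$$
The coordinates of $x,y,z$ have degrees $0,0,2$. Let $\mathbb T\subset(\mathbb C^*)^3$ be the torus of scalings preserving $f$.

The *quasi-BPS category* $\mathbb S_G\subset\mathrm{MF}_G$ consists of factorizations built from representations with weights in
$$\Pi=\mathrm{conv}(W_G\cdot2\rho)=\sum_{\alpha>0}[-\alpha,\alpha].$$
For $GL_m$, translating $\Pi$ by $\frac wm(1,\dots,1)$ gives a category $\mathbb S(m)_w$. These categories underlie Pădurariu's PBW theorem for the K-theoretic Hall algebra of $\mathbb C^3$, and the problem of computing them is posed in [P]. They are the semiorthogonal building blocks of the DT categories of $\mathrm{Hilb}(\mathbb C^3)$ [PT1]. See [BPT] for semiorthogonal decompositions of general stacks.

### Previous results

Put $n=\gcd(m,w)$.

* Pădurariu and Toda [PT1] showed that the localized $\mathbb T$-equivariant K-theory of $\mathbb S(m)_w$ has dimension $p(n)$, the number of partitions of $n$. They expected an integral isomorphism with the K-theory of $(\mathbb C^3)^n/\mathfrak S_n$, and raised its categorical analogue. They proved the K-theoretic statement for $n=1$, modulo torsion [PT2].
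* For $n=1$ they conjectured a description of the category, announced the case $m=2$, and reduced to it their conjecture on K3 surfaces with isotropic Mukai vector [PT3].
* Cautis, Pădurariu and Toda have announced a computation of the categories for $GL_m$ [CPT]. I know of no written account, so I cannot compare statements and claim no priority for that case. Related recent work is [BLM]. I know of no such computation for other groups.
* Gunningham [Gu] decomposed the category of D-modules on $\mathfrak g/G$ by cuspidal data, and found that the Mackey filtration does not split.

### The dg Hecke algebra

Let $W$ be a finite reflection group on a Euclidean space with complexification $\mathfrak z$, and fix a chamber. For a reflection $s$, let $\varepsilon_s$ be the unit normal vector pointing towards the chamber. Put
$$V=\mathfrak z^3,\qquad S=\mathbb C[V],\qquad SW=S\rtimes W .$$
The three sets of generators have degrees $0,0,2$ in $S$, and degrees $1,1,-1$ in $\bigwedge V$. Let $\Delta_s\in\bigwedge^3V$ be the product of the three copies of $\varepsilon_s$. For a conjugation-invariant function $k$ on reflections, define
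$$\mathsf H=\Big(\bigwedge V\rtimes W,\ \partial\Big),\qquad \partial V=0,\qquad \partial s=k_s\Delta_s\quad(s\text{ simple}).$$
This derivation exists: it is the commutator with $\frac12\sum k_s\Delta_ss$, summed over all reflections.

Let $\kappa\in V\otimes V^*\subset\mathsf H\otimes S$ be the canonical element. The Koszul dual algebra is
$$\mathsf A(W,k)=\operatorname{End}_{\mathsf H}(\mathsf H\otimes S,\ \partial+\kappa)=\big(\mathsf H\otimes\operatorname{End}S,\ \partial+[\kappa,-]\big).$$
Here $\operatorname{End}S$ is spanned by the linear maps that are homogeneous in each of $x,y,z$.

### Results

A *cuspidal datum* consists of a standard Levi subgroup $L$, a nilpotent orbit in $\mathfrak l$, and an irreducible $L$-equivariant cuspidal local system on it. Let $\mathfrak z$ be the centre of $\mathfrak l$, let $W=N_G(L)/L$, and let $h$ be the semisimple element of an $\mathfrak{sl}_2$-triple for the orbit.

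Simple reflections $s$ of $W$ correspond to minimal standard Levi subgroups $M_s\supsetneq L$. Let $k_s>0$ be the number for which the smallest eigenvalue of $\operatorname{ad}(h/2+k_s\varepsilon_s)$ on the positive part of $\mathfrak m_s/\mathfrak l$ is $1$. (Compare the parameters in [L3].) For $L=T$ this gives $k_{s_\alpha}=|\alpha^\vee|/2$.

**Theorem A.** *There is a $\mathbb T$-equivariant equivalence of dg categories*
$$\mathbb S_G\simeq\bigoplus_{\text{cuspidal data}}\operatorname{Perf}\mathsf A(W,k),$$
*and $H^*\mathsf A(W,k)=SW$. The $R(\mathbb T)$-module $K_0^{\mathbb T}(\mathbb S_G)$ is free. Its rank is the number of irreducible equivariant local systems on nilpotent orbits of $\mathfrak g$.*

**Corollary B.** *Let $n=\gcd(m,w)$, and let $\mathfrak S_n$ act on $\mathfrak z=\mathbb C^n$.*

1. *$\mathbb S(m)_w\simeq\operatorname{Perf}\mathsf A(\mathfrak S_n,1)$. In particular it depends only on $n$.*
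2. *If $n=1$, the object $\mathcal E_{m,w}$ of [PT1] generates $\mathbb S(m)_w$ and gives an equivalence with $\mathrm{MF}(\mathbb C^3,0)$.*
3. *$K_0^{\mathbb T}(\mathbb S(m)_w)\cong R(\mathbb T)\otimes R(\mathfrak S_n)=K_0^{\mathbb T}([(\mathbb C^3)^n/\mathfrak S_n])$.*
4. *$\mathbb S(m)_w$ is dg equivalent to $\mathrm{MF}([(\mathbb C^3)^n/\mathfrak S_n],0)$ if and only if $n\le2$.*

*Parts 1, 2 and 4 also hold for the idempotent-completed $\mathbb Z/2$-graded categories.*

We first show that cuspidal objects form a semisimple category (§3), and match them with Lusztig's cuspidal sheaves (§4, §5). We then classify the possible dg structures on a block (§6), and find the right one by adding a quadratic term to $f$ (§7).

The weight estimates in §2 follow [ŠV] and [P]. Lemma 3.1 is a version of the support lemma of [PT2], and the Serre duality in §3 is close to that of [PT4].

## 2. Induction and restriction

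Write $\mathcal O=\mathbb C[\mathfrak g^3]$ and $R=\mathcal O^G$. A factorization is a finitely generated graded equivariant $\mathcal O$-module with an endomorphism $d$ of degree $1$ such that $d^2=f$. Every object of $\mathrm{MF}_G$ has a model with projective underlying module.

All functors are derived. $\operatorname{Hom}$ denotes a complex and $\operatorname{Hom}^*$ its cohomology. Generation allows shifts, cones and summands. We call characters of $\mathbb T$ *charges*, and $\mathbb T$-equivariant objects *homogeneous*. We use the following standard facts.

**(F1)** The Koszul equivalence $D^b\mathrm{Coh}(\mathcal C_G)\simeq\mathrm{MF}_G$ sends $M$ to $M\otimes\mathbb C[z]$ with a twisted differential [Is, Hi]. It is $\mathbb C[\mathfrak g^2]^G$-linear and holds for homogeneous objects too. In particular, idempotents split.

**(F2)** External products generate $\mathrm{MF}_{G\times G'}$, by (F1) and [DG, §4.2].

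**(F3)** The support of $F$ is the set of points $\xi\in f^{-1}(0)$ with $H^*(F|_\xi)\ne0$. It is closed, it lies in the critical locus, and $F$ is locally contractible off it.

**(F4)** A homogeneous $F$ has a minimal model, with underlying module $H^*(F|_0)\otimes\mathcal O$.

**(F5)** Let $\mathbb V$ be the sum of the irreducible representations with weights in $\Pi$. The algebra $\Gamma=(\operatorname{End}\mathbb V\otimes\mathcal O)^G$ is finite over $R$ and has finite global dimension [ŠV, Theorem 1.6.1]. So $\mathbb S_G$ is the category of factorizations of $f$ over $\Gamma$. Its inclusion in $\mathrm{MF}_G$ has the right adjoint $(\mathbb V^*\otimes-)^G$.

By (F2) and (F5), external products generate $\mathbb S_{G\times G'}$. In particular $\mathbb S_G=\mathbb S_{\bar G}\otimes\operatorname{Perf}\mathbb C[\mathfrak z(\mathfrak g)^3]$, where $\bar G=G/Z(G)^\circ$. Dualizing, and multiplying $d$ by $\sqrt{-1}$, identifies $\mathbb S_G$ with its opposite.

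Let $P$ be the parabolic subgroup of a cocharacter $\lambda$ of $T$. Write $\mathfrak p=\mathfrak l\oplus\mathfrak n$ for the zero and positive weight spaces, and $n_\lambda=\langle\lambda,\det\mathfrak n\rangle$. Then $\Pi$ is cut out by the inequalities $\langle\lambda,\mu\rangle\le n_\lambda$. Using
$$\mathfrak l^3/L\xleftarrow{q}\mathfrak p^3/P\xrightarrow{p}\mathfrak g^3/G,$$
define
$$\operatorname{Ind}_PF'=p_*(q^*F'\otimes\det\mathfrak n^{-1}),\qquad\operatorname{Res}_PF=(F|_{\mathfrak l^3}\otimes\det\mathfrak n)^\lambda .$$
Both functors are $R$-linear and transitive.

**Lemma 2.1.** *These functors preserve quasi-BPS categories, and on them $\operatorname{Res}_P$ is left adjoint to $\operatorname{Ind}_P$. Up to shifts, $\operatorname{Ind}_P$ commutes with duality, and corresponds under (F1) to pull-push along $\mathcal C_L\leftarrow\mathcal C_P\to\mathcal C_G$.*

*Proof.* The face of $\Pi$ where $\lambda$ is minimal is $\Pi_L-\det\mathfrak n$. So $\operatorname{Res}_P$ maps $\mathbb S_G$ to $\mathbb S_L$.

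Take $P$ standard, and let $U_\nu$ be the irreducible $L$-module of lowest weight $\nu\in\Pi_L$. Use the Koszul resolution of $\mathfrak p^3\subset\mathfrak g^3$. It shows that the induction of $U_\nu\otimes\mathbb C[\mathfrak l^3]$ is an iterated cone of the complexes
$$H^*(G/B,\ \nu-\det\mathfrak n+\sigma)\otimes\mathcal O .$$
There is one for each vector in a weight basis of $\bigwedge\mathfrak n^3$, of weight $\sigma=\sum_{\alpha\in\mathfrak n}j_\alpha\alpha$ with $0\le j_\alpha\le3$. By Borel–Weil–Bott, this cohomology is zero or irreducible. Its lowest weight $\mu$ satisfies
$$\mu-\rho=w\vartheta,\qquad\vartheta=(\nu-\rho_L)+\sum_{\alpha\in\mathfrak n}(j_\alpha-\tfrac32)\alpha\in\tfrac32\Pi,\tag{1}$$
for some $w\in W_G$. Hence $\mu\in\Pi$. So for $F'\in\mathbb S_L$, the counit of (F5) at $\operatorname{Ind}_PF'$ is a quasi-isomorphism of underlying complexes of modules. Thus $\operatorname{Ind}_PF'\in\mathbb S_G$.

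The complex $\operatorname{Hom}(F,\operatorname{Ind}_PF')$ is the $L$-invariant part of
$$\bigwedge\mathfrak n^*\otimes\mathcal Hom(F|_{\mathfrak p^3},\ q^*F'\otimes\det\mathfrak n^{-1}).$$
All $\lambda$-weights here are $\le0$, and the weight zero part is $\mathcal Hom(\operatorname{Res}_PF,F')$. This is the adjunction.

The duality statement holds because the relative canonical bundle of $p$ is $\det\mathfrak n^{-2}$. Finally, pullback to $\mathcal C_P$ adjoins $\mathbb C[\mathfrak n^2]\otimes\bigwedge\mathfrak n^*$. Under (F1), the factor $\bigwedge\mathfrak n^*$ becomes the Koszul resolution of $\det\mathfrak n^{-1}$ on the locus $z\in\mathfrak p$. ∎

**Lemma 2.2.** *Let $P,P'$ be standard, with $\dim\mathfrak z(\mathfrak l')\le\dim\mathfrak z(\mathfrak l)$. Let $F'\in\mathbb S_{L'}$ be homogeneous, with the weights of $H^*(F'|_0)$ in the relative interior of $\Pi_{L'}$. Then*
$$\dim H^*\big((\operatorname{Res}_P\operatorname{Ind}_{P'}F')|_0\big)\le\#\{g\in L\backslash G:gL'g^{-1}=L\}\cdot\dim H^*(F'|_0).$$

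*Proof.* Use the minimal model of $F'$. The cohomology of $(\operatorname{Ind}_{P'}F')|_0$ is a subquotient of the sum of the representations (1), formed for $P'$ and the constituents $U_\nu$ of $H^*(F'|_0)$.

Such a representation contributes to $\operatorname{Res}_P$ only if $w^{-1}\lambda$ attains its minimum on $\frac32\Pi$ at $\vartheta$. Since $\nu-\rho_{L'}$ is interior to $\frac32\Pi_{L'}$, this forces $wL'w^{-1}\subset L$. By the dimension hypothesis, equality holds.

Each $j_\alpha$ is then $0$ or $3$, according to the sign of $\langle w^{-1}\lambda,\alpha\rangle$. So the coset $W_Lw$ determines the basis vector. Its contribution is the irreducible $L$-module of lowest weight $\mu$, and $\mu-\rho_L=w(\nu-\rho_{L'})-\det\mathfrak n$. By Weyl's formula this module has dimension $\dim U_\nu$. ∎

## 3. Cuspidal objects

Call $F\in\mathbb S_G$ *cuspidal* if $\operatorname{Res}_PF=0$ for all $P\ne G$. The weights of $H^*(F|_0)$ then lie in the relative interior of $\Pi$. Cuspidal objects form a subcategory $\mathrm{Cusp}_G$ stable under duality. By Lemma 2.1 it is orthogonal, on both sides, to all properly induced objects.

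In §3 and §4, $G$ is semisimple.

**Lemma 3.1.** *Cuspidal objects are supported on the nullcone of $\mathfrak g^3$. Hence their $\operatorname{Hom}^*$ spaces are finite-dimensional.*

*Proof.* The critical locus of $f$ consists of commuting triples, and its closed orbits meet $\mathfrak t^3$. Suppose that $H=H^*(F|_\xi)\ne0$ for some $0\ne\xi\in\mathfrak t^3$. Choose $\lambda$ whose centralizer $L$ is the stabilizer of $\xi$.

Differentiate $d^2=f$ twice, using an equivariant connection. This shows that the operators $\partial_vd$ make $H$ a $T$-equivariant module over the Clifford algebra of the Hessian of $f$ at $\xi$.

The Hessian pairs $\mathfrak g_\alpha^3$ with $\mathfrak g_{-\alpha}^3$ by a nonzero multiple of $\det(\alpha(\xi),\cdot,\cdot)$. This has rank two for $\alpha\in\mathfrak n$. Choose two vectors in each such $\mathfrak g_\alpha^3$ that are independent modulo the kernel. They span a Lagrangian in a nondegenerate subspace, so their Clifford product acts nontrivially on $H$.

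This product has $\lambda$-weight $2n_\lambda$, while the weights of $H$ lie in $[-n_\lambda,n_\lambda]$. So the weight $-n_\lambda$ occurs in $H$, and $\operatorname{Res}_PF\ne0$. ∎

**Proposition 3.2.** *Suppose that $\mathrm{Cusp}_G$ is a direct factor of $\mathbb S_G$. Then it is generated by finitely many mutually orthogonal homogeneous objects $c$ with $\operatorname{End}^*(c)=\mathbb C$.*

We call these objects the *simple cuspidals*. The hypothesis is verified in §5.

*Proof.* We may assume $G\neq1$.

**Step 1: a homogeneous generator.** A cuspidal object is killed by a power of the augmentation ideal of $R$. So it is a summand of its tensor product with the Koszul complex on a suitable system of parameters. That product is built from the simple $\Gamma$-modules supported at the origin, which are homogeneous. Their cuspidal components give a homogeneous generator $F$.

Let $U\otimes\mathcal O$ be the minimal model of $F$, and put $A=\operatorname{End}F=(\operatorname{End}U\otimes\mathcal O)^G$. This dg algebra is proper by Lemma 3.1.

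**Step 2: $A$ is smooth.** The diagonal bimodule of $\mathbb S_G$ is represented by $\Gamma$, viewed as a factorization of $f\otimes1-1\otimes f$ over $\Gamma\otimes\Gamma^{op}$. Such factorizations are generated by external products, so this bimodule is perfect. The same then holds for a direct factor.

**Step 3: the bimodule $A^*$ is a shift of $A$.** The ring $R$ is factorial and Cohen–Macaulay, hence Gorenstein. By Van den Bergh's criterion ([VdB], [ŠV, §4.4]), the module of covariants for a highest weight $\chi$ is Cohen–Macaulay if $\chi+2\rho$ is interior to $3\Pi$. The weights of $\operatorname{End}U$ are interior to $2\Pi$. So $A$ is a maximal Cohen–Macaulay $R$-module.

Triples that generate $\mathfrak g$ have closed orbits and central stabilizers. Their complement has codimension at least two. Indeed, a generic pair generates $\mathfrak g$, so the equation of a divisor in the complement could involve none of $x,y,z$. The supertrace pairing $A\times A\to R$ is perfect over the image of the generating triples. By reflexivity, $A\cong\operatorname{Hom}_R(A,R)$ as dg bimodules.

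Since $H^*A$ has finite length, local duality identifies the right side with a shift of $A^*$.

**Step 4: the class of the diagonal.** Put $A^e=A\otimes A^{op}$. Under (F1), objects of $\operatorname{Perf}A^e$ are supported where both variables $x$ are nilpotent. This locus has finitely many strata $(\mathfrak g_e\times\mathfrak g_{e'})/(G_e\times G_{e'})$, where subscripts denote centralizers.

The Grothendieck group of such a stratum is $R(G_e)\otimes R(G_{e'})$. By dévissage, the class of any object of $\operatorname{Perf}A^e$ in $K_0(\mathrm{MF}_{G\times G})$ is a combination of external products. Apply the retraction $\mathrm{MF}_G\to\mathrm{Cusp}_G$ in both factors to obtain
$$[A]=\sum\pm[F_i\boxtimes F_i']\in K_0(A^e).$$

**Step 5: separability.** A perfect bimodule acts on $HH_*(A)$, and the action depends only on its class in $K_0$ [K1]. The diagonal acts as the identity. The image of the action of $F_i\boxtimes F_i'$ lies in the span of the Chern character of $F_i$. So these Chern characters span $HH_*(A)$.

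Add the $F_i$ to the generator. The conclusions of Steps 2 and 3 are Morita invariant, and now $H^*A\to HH_*(A)$ is surjective.

Let $A^!=\operatorname{Hom}_{A^e}(A,A^e)$. By smoothness, this surjection is the map
$$\operatorname{Hom}^*_{A^e}(A^!,A^e)\to\operatorname{Hom}^*_{A^e}(A^!,A)$$
induced by multiplication. The bimodule $A^!$ is inverse to $A^*$ [Sh], so it is a shift of $A$. Therefore multiplication $A^e\to A$ has a section.

Taking cohomology, $H^*A$ is separable, hence a product of graded matrix algebras. This gives the objects $c$. They are homogeneous, because $\mathbb T$ fixes a complete set of primitive idempotents of the homogeneous generator. ∎

## 4. Quantization

We use the following results on cuspidal local systems.

**(L1)** A simple equivariant D-module on a semisimple Lie algebra is cuspidal if it and its Fourier transform have nilpotent support [L2, Mi].

**(L2)** There is at most one cuspidal local system with a given central character [L1].

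**(L3)** For a cuspidal datum, $W$ is a reflection group on $\mathfrak z$, with simple reflections as in §1. It acts simply transitively on the parabolic subgroups with Levi factor $L$. It fixes the cuspidal local system, and the resulting central extension of $W$ by $\mathbb C^*$ splits [L1, Theorem 9.2; L3, §2].

**(L4)** The number of irreducible equivariant local systems on nilpotent orbits is $\sum\#\operatorname{Irr}W$, summed over cuspidal data [L1, Theorems 6.5 and 9.2].

Let $Q=\langle x,y\rangle$. Let $r$ be a variable with the degree and charge of $z$, and let $\mathbb T_0\subset\mathbb T$ be the subtorus fixing $z$.

**Proposition 4.1.** *Each simple cuspidal $c$ determines a simple cuspidal D-module $M(c)$, with the following properties.*

1. *The map $c\mapsto M(c)$ is injective. For automorphisms $\sigma$ of $G$ preserving the form, there are identifications $\operatorname{Hom}^0(\sigma^*c,c)=\operatorname{Hom}(\sigma^*M(c),M(c))$ compatible with composition.*
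2. *The object $c$ extends to a homogeneous factorization $c^r$ of $f-rQ$, with $\operatorname{End}^*(c^r)=\mathbb C[r]$. An invariant polynomial $u(z)$ acts on it as $u(rh/2)$, where $h$ belongs to the orbit of $M(c)$.*

*Proof.* Let $D_\hbar$ be the Weyl algebra generated by $x$ and $y=\pm\hbar\partial_x$. Regard $(z,r)$ as an element of the Lie algebra of $G\times\mathbb T_0$, acting on $\mathfrak g$ by $x\mapsto[z,x]-rx$. Let $\mu$ be the quantum moment map, so that $[\mu(\xi),-]$ is $\hbar$ times the action of $\xi$. Choose the sign so that $\mu(z,r)\equiv f-rQ$ modulo $\hbar$.

Let $U\otimes\mathcal O$ be the minimal model of $c$. The element $f_\hbar=\mu(z,r)+\hbar\,(z,r)_U$ is central in
$$(\operatorname{End}U\otimes D_\hbar[z,r])^{G\times\mathbb T_0},$$
because $(z,r)$ kills itself in the adjoint representation.

We deform the differential of $c$ order by order. The obstruction at $\hbar^ir^j$ lies in $\operatorname{End}^{2-2j}(c)$, with charge opposite to that of $\hbar^ir^j$. It vanishes unless $i=j=1$. So for a suitable constant $b$ we can solve
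$$d^2=f_\hbar+b\hbar r .$$
The solution is polynomial, by homogeneity. Call the resulting object $\hat c$, and let $c^r$ be its reduction modulo $\hbar$. Their endomorphism cohomologies are $\mathbb C[\hbar,r]$ and $\mathbb C[r]$.

**Part 1.** Setting $\hbar=1$ and $z=r=0$ gives a complex $M^\bullet=U\otimes D$ of right D-modules. The derivatives of $d$ in $z$ are homotopies, which show that its cohomology is $G$-equivariant.

Filter $M^\bullet$ by degree in $y$, or by degree in $x$. In both cases the associated graded complex is $c|_{z=0}$. By Lemma 3.1, the cohomology and its Fourier transform have nilpotent support. By (L1) and (L2), all composition factors are isomorphic to the cuspidal module with the central character of $c$.

Let $c'$ be another simple cuspidal. At $r=0$, the space $\operatorname{Hom}^*(\hat c,\hat c')$ is free over $\mathbb C[\hbar]$ and reduces to $\operatorname{Hom}^*(c,c')$. At $\hbar=1$ it is the abutment of the $z$-adic spectral sequence starting from
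$$\big(\operatorname{Ext}_D^*(M^\bullet,M'^\bullet)\otimes\mathbb C[z]\big)^G .$$
In particular $M^\bullet$ is not acyclic. The lowest possible Ext group consists of the maps from the top cohomology of $M^\bullet$ to the bottom cohomology of $M'^\bullet$. It survives for degree reasons, and it is nonzero if the central characters agree.

Taking $c'=c$ shows that $M^\bullet$ has a single cohomology module $M(c)$, which is simple. Taking $c'\ne c$ gives injectivity. For $\sigma^*c$, specialize a homogeneous generator of $\operatorname{Hom}^*(\sigma^*\hat c,\hat c)$ at $\hbar=0$ and at $\hbar=1$. This gives the identifications.

**Part 2.** By degree and charge, a homogeneous $u(z)$ acts on $\hat c$ as $u_0r^{\deg u}$ for a constant $u_0$. Let $e$ be a point of the open orbit in the support of $M(c)$, with $[h,e]=2e$.

Set $\hbar=1$ and $z=rh/2$, and take the fibre of the right D-module $\hat c$ at $x=e$. There $d^2=r\Theta$, where $\Theta$ differs by a constant from the action of $(h/2,1)$. So $\Theta$ is diagonalizable, and it is null-homotopic modulo $r$.

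Thus $\ker\Theta$ is a complex of free $\mathbb C[r]$-modules whose reduction modulo $r$ computes the derived fibre of $M(c)$ at $e$. That fibre is nonzero and lies in one degree. So $H^*(\ker\Theta)$ is a nonzero free $\mathbb C[r]$-module. The element $u(z)$ acts on it as $u(rh/2)$, whence $u_0=u(h/2)$. ∎

## 5. The block decomposition

**Lemma 5.1.** *The rank of $K_0^{\mathbb T}(\mathbb S_G)$ is at least the number of irreducible equivariant local systems on nilpotent orbits.*

*Proof.* We allow half-integral charges, which does not affect ranks. For a nilpotent $e$, let $\pi:Y\to\mathfrak g$ be a projective resolution of the normalization of $\overline{Ge}$ in $G/G_e^\circ$. Choose it equivariant for $G$, for $\pi_0(G_e)$ and for scaling. Put
$$F_Y=\pi_*\big(\Omega_Y^\bullet\otimes\mathbb C[y,z],\ \iota_z+d_Y\langle x,y\rangle\wedge\big).$$
This is a factorization of $f$. It is homogeneous once $\Omega^i_Y$ is twisted by the charge of $Q^{-i}$.

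We show that $F_Y\in\mathbb S_G$ by a weight argument as in [Te]. By properness, $\pi^{-1}(\mathfrak p)$ is the union of the attracting cells of $\lambda$. Let $Y_0$ be a fixed component, with normal bundle $N^+\oplus N^-$ split by the sign of the weight. The local cohomology of $\Omega_Y^i$ along its cell is built from the cohomology of
$$\Omega_Y^i|_{Y_0}\otimes\det N^-\otimes\operatorname{Sym}N^-\otimes\operatorname{Sym}(N^+)^*,$$
whose weights are $\le0$. So $R\Gamma_{\mathfrak p}(\pi_*\Omega_Y^i)$ has weights $\le0$.

If $j$ is the largest $\lambda$-weight of a generator in the minimal resolution of $\pi_*\Omega^i_Y$, then $j-n_\lambda$ occurs in this local cohomology. Hence $j\le n_\lambda$ for every $\lambda$, and $F_Y\in\mathbb S_G$.

For $\tau\in\operatorname{Irr}\pi_0(G_e)$, let $F_{e,\tau}$ be the multiplicity object of $\tau$ in $F_Y$. Its fibre at $(e',0,0)$ vanishes for $e'\notin\overline{Ge}$.

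At $(e,0,0)$, take the class of the fibre in $R(G_{e,h}\times\mathbb T)$, with $\mathbb T$ twisted by $h$ so as to fix $e$. It is $\tau$, up to duality, times the Euler classes of the conormal space and the twisted cotangent space of the orbit. The torus $\mathbb T$ has no invariants in either space, so these Euler classes are not zero divisors. By triangularity the classes $[F_{e,\tau}]$ are independent. ∎

**Theorem 5.2.** *Simple cuspidals of $\bar L$ correspond bijectively to cuspidal local systems for $L$. The category $\mathbb S_G$ is the orthogonal sum, over cuspidal data, of the subcategories generated by*
$$I=\operatorname{Ind}_P(c\boxtimes S).$$
*Moreover $\operatorname{End}^*(I)=SW$. The summands $I_\tau$ for $\tau\in\operatorname{Irr}W$, taken over all cuspidal data, form a basis of $K_0^{\mathbb T}(\mathbb S_G)$.*

*Proof.* We use induction on the semisimple rank, and may assume that $G$ is semisimple. In Steps 1–3, $L$ is proper. Write $\tilde c=c\boxtimes S$.

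**Step 1: the generic locus.** Let $\mathfrak z^2_{\rm reg}$ be the set of pairs with centralizer $L$. Its complement in $\mathfrak z^2$ has codimension two. We localize away from the image of that complement in $\mathfrak g^2/\!/G$.

Let $\mathcal C_L^\circ\subset\mathcal C_L$ be the open substack on which the Koszul complex of $(\operatorname{ad}x,\operatorname{ad}y)$ on $\mathfrak g/\mathfrak l$ is acyclic. Over it, $\mathcal C_P\to\mathcal C_L$ is an isomorphism and the map to $\mathcal C_G$ is étale.

After localization, $\tilde c$ is supported on pairs whose semisimple part lies in $\mathfrak z^2_{\rm reg}$. This locus is the full preimage in $\mathcal C_L^\circ$ of its image in $\mathcal C_G$. By Jordan decomposition, it is a $W$-torsor over that image. Therefore, over $\mathfrak z^2_{\rm reg}$,
$$\operatorname{End}^*(I)=\bigoplus_{w\in W}\operatorname{Hom}^*(w^*\tilde c,\tilde c)=SW\tag{2}$$
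as algebras. The second equality uses Proposition 4.1(1) and (L3).

**Step 2: freeness.** By induction, $\operatorname{Res}_PI=(c\boxtimes M)\oplus F'$. Here $M$ is a perfect homogeneous $S$-module and $F'$ lies in the other blocks. Adjunction gives $\operatorname{End}I=M^\vee$.

By (2), $H^*M$ has generic rank $|W|$. By Lemma 2.2, the minimal model of $M$ has rank at most $|W|$, with equality only if $F'=0$. So $F'=0$, and $M$ is free with zero differential.

Sections of a free module extend across codimension two. Hence (2) holds globally.

**Step 3: orthogonality.** The vanishing of $F'$ gives orthogonality for different data with the same $L$. By (L3), distinct standard Levi subgroups that carry cuspidal data are not conjugate. For these, Lemma 2.2 gives orthogonality in one direction, and duality gives the other.

**Step 4: generation.** For any $F$, the spaces $\operatorname{Hom}^*(I,F)$ and $\operatorname{Hom}^*(F,I)$ are finitely generated over $R$, hence over $SW$. Since $SW$ has finite global dimension, the corresponding dg modules are perfect. So the properly induced blocks are admissible.

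Suppose that $F$ is left orthogonal to them and is not cuspidal. Take a minimal standard $P$ with $\operatorname{Res}_PF\ne0$. This restriction is cuspidal, so by induction it has a nonzero map to a shift of some $\tilde c$. That contradicts adjunction.

Thus $\mathbb S_G$ is the direct sum of the properly induced blocks and $\mathrm{Cusp}_G$. Propositions 3.2 and 4.1 now apply to $G$.

**Step 5: counting.** Let $F$ be a homogeneous object of a block. A finite projective resolution of $\operatorname{Hom}^*(I,F)$ lifts, one step at a time, to an expression of $F$ as an iterated cone of twists of the $I_\tau$. So the $I_\tau$ span $K_0^{\mathbb T}(\mathbb S_G)$.

By Lemma 5.1 and (L4), their number is at least $\sum\#\operatorname{Irr}W$, summed over all of Lusztig's data. So the injection $c\mapsto M(c)$ is a bijection for $G$, and the $I_\tau$ are a basis. ∎

## 6. Classification of the dg structures

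Say that a homogeneous dg algebra $A$ has *Hecke type* if it comes with the following data:

* an identification $H^*A=SW$;
* a map $\phi:S\to A$ inducing the inclusion;
* for each simple reflection $s$, a factorization $S\to A_s\to A$ of $\phi$ inducing $S\subset S\langle s\rangle\subset SW$.

By transitivity of induction, $\operatorname{End}I$ has Hecke type, with $A_s$ the corresponding algebra for $M_s$.

The groups $HH^i(S,SW)$ are computed by the Koszul complex with terms $\bigwedge^iV\otimes SW$. Also $HH^*(SW)=HH^*(S,SW)^W$. So a class in $HH^i$ lowers polynomial degree by at most $i$.

The classes that lower it by exactly $i$ are spanned by the $\omega\otimes g\in\bigwedge^iV\otimes\mathbb CW$ with $\omega\wedge(1-g)V=0$. Projecting $SW\to\mathbb CW$ shows that their cup product is the product in $\bigwedge V\otimes\mathbb CW$. Put $\theta_s=\Delta_s\otimes s$.

**Proposition 6.1.** *An algebra of Hecke type determines a conjugation-invariant function $\gamma$ on reflections. For simple $s$, the value $\gamma_s$ depends only on $S\to A_s$. The algebra has a minimal model with $m_4=0$ and*
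$$[m_6]=\pm\Big(\sum_s\gamma_s\theta_s\Big)^2,\tag{3}$$
*with a universal sign. The function $\gamma$ determines $A$ up to homogeneous quasi-isomorphism.*

*Proof.* Pass to a homogeneous minimal $A_\infty$ model. Since $SW$ is even, only the operations $m_{2j+2}$ and the components $\phi_{2j+1}$ occur. These have degree $-2j$ and charge zero. So they lower the degree in each of $x,y,z$ by $j$.

The morphism equation in arity four says that $m_4|_S$ is a coboundary. Hence $[m_4]=0$, and we may assume $m_4=0$. Then $\phi_3$ is a cocycle, and its class has the form
$$[\phi_3]=\omega\otimes1+\sum_s\gamma_s\theta_s,\qquad\omega\in\textstyle\bigwedge^3V .$$
The equation in arity six gives $[m_6|_S]=\pm[\phi_3]^2$. Since $\omega\otimes1$ is odd and supercentral, it drops out, which proves (3).

For $j\ge3$ we have $3j>2j+2$, so the group containing the class of $m_{2j+2}$ vanishes. By the usual obstruction theory, $[m_6]$ determines the $A_\infty$ structure.

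Now let $s$ be simple. In minimal models, the map $A_s\to A$ has a cubic component $\psi_3$. It is a cocycle on $S\langle s\rangle$, so $[\psi_3|_S]$ is $s$-invariant. The class $[\phi_3]$ is the sum of $[\psi_3|_S]$ and the corresponding class for $S\to A_s$.

The reflection $s$ negates $\theta_s$ and sends each other $\theta_t$ to $\theta_{sts}$. Hence $\gamma_s$ is the coefficient for $A_s$, and $\gamma_t=\gamma_{sts}$. The same argument shows that $\gamma$ is independent of the minimal model. ∎

Suppose that $\dim\mathfrak z=1$ and $W=\{1,s\}$. Let $\mathsf C$ be the cone of $\phi$ as a dg $S$-bimodule, so that $H^*\mathsf C=Ss$. The graphs of $1$ and $s$ meet transversally, so
$$\operatorname{Hom}^*_{S\otimes S}(\mathsf C,S)=\operatorname{Ext}^3_{S\otimes S}(Ss,S)=\mathbb C,$$
in total degree one. Let $\delta\in\mathbb C$ be the connecting morphism.

In the minimal model, the first higher operations of the bimodule $A$ are left and right multiplication by $\phi_3$. The class of their component $Ss\to S$ is $\delta$. Therefore
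$$\delta=C_1\gamma_s\tag{4}$$
for a universal constant $C_1$.

**Lemma 6.2.** *If all $k_s$ are nonzero, $\mathsf A(W,k)$ has Hecke type with $\gamma=C_2k$, for a universal constant $C_2\ne0$.*

*Proof.* Filter by exterior degree, so that the first differential is $[\kappa,-]$. The elements $w\otimes w$ commute with $\kappa$. The complex $(\bigwedge V\otimes\operatorname{End}S,[\kappa,-])$ computes $\operatorname{Ext}_S^*(S,S)=S$. Hence $H^*\mathsf A=SW$.

Let $\phi$ be the action by multiplication operators, and put $\mathsf A_s=(\bigwedge V\rtimes\langle s\rangle)\otimes\operatorname{End}S$. This is quasi-isomorphic to the rank one algebra tensored with $\mathbb C[V^s]$. So we may assume $\dim\mathfrak z=1$. Rescaling $z$ shows that $\gamma_s$ is proportional to $k_s$.

If $\gamma_s=0$, then $\phi$ has a bimodule retraction by (4). The functor $N\mapsto N\otimes_S(\mathsf H\otimes S)$ is then faithful on perfect $S$-modules.

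Take for $N$ the Koszul resolution of $\mathbb C$. Its image is homotopy equivalent to $\mathsf H$. The induced map on endomorphisms is the natural map $\bigwedge V\to H^*\mathsf H$, which kills $\Delta_s$. This is a contradiction. ∎

## 7. The parameters

**Proposition 7.1.** *For $A=\operatorname{End}I$ we have $\gamma_s=\pm C_3k_s$, for a universal constant $C_3\ne0$.*

*Proof.* Replacing $G$ by $\bar M_s$, we may assume that $\mathfrak z=\mathbb C\varepsilon$ and $W=\{1,s\}$. In the coordinates along $\varepsilon$ we have $S=\mathbb C[x,y,z]$ and $Q|_V=xy$.

Let $\psi,\psi^*$ be the two odd elementary matrices on $\mathbb C^{1|1}$. Put
$$N=(S[r]\otimes\mathbb C^{1|1},\ x\psi-ry\psi^*),\qquad J=\operatorname{Ind}_P(c^r\boxtimes N).$$
Then $J$ is a factorization of $f-rQ$. Let $\mathbb H=\operatorname{End}^*(J)^{\mathbb T_0}$.

**Step 1: $\mathbb H$ is a graded Hecke algebra.** Modulo $r$, the object $J$ is the cone of $x:I\to I$. Its endomorphisms are computed by a spectral sequence starting from
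$$\operatorname{Ext}^*_{SW}(SW/x,SW/x)=\textstyle\bigwedge[x^\vee]\otimes(\mathbb C[y,z]\rtimes W).$$
The classes $x^\vee$ and $y$ have the same nonzero $\mathbb T_0$-weight. So the invariant part is $\mathbb C[z]\rtimes W$, which is even. It follows that $\mathbb H$ is free over $\mathbb C[r]$ with this quotient. Hence
$$sz+zs=r(a+a's)$$
for some constants $a,a'$.

The quadratic invariant of the third variable of $\mathfrak g^3$ is central. By Proposition 4.1 it acts as $z^2$ plus a multiple of $r^2$. So $0=[s,z^2]=ra'[s,z]$, and $a'=0$.

**Step 2: $a=\pm2k_s$.** Set $r=1$. By Proposition 4.1, the support of $c^r$ is nonempty, and on it the semisimple part of the third variable is conjugate to $h/2$. The support is closed, and stable under conjugation and under scaling of the first two variables. So it contains $(0,0,h/2)$.

Put $\zeta=h/2+k_s\varepsilon$. Its eigenvalues on $\mathfrak n$ are at least $1$, so its centralizer lies in $L$. Choose $0\ne x_0\in\mathfrak n$ with $[\zeta,x_0]=x_0$. Let $\xi=(x_0,0,\zeta)$, and consider the finite-dimensional $\mathbb H$-module $H=H^*(J|_\xi)$.

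A point $gP$ of the fibre of $p$ over $\xi$ contributes to $H$ only if $g^{-1}\zeta$ is $P$-conjugate to some $h/2+t\varepsilon$. Comparing norms gives $t=\pm k_s$. If $t=k_s$, then $gP=P$. If $t=-k_s$, use a lift of $s$ fixing $h$ to see that $g\mathfrak p$ is the opposite parabolic. This is impossible, because $g\mathfrak p$ contains $x_0$. So only the point $P$ contributes, and $k_s$ is the only possible eigenvalue of $z$ on $H$.

To see that $H\ne0$, restrict $J$ to $\mathfrak g^2\times\mathfrak l$. The map $G\times_P\mathfrak p\to\mathfrak g$ is étale at $[1,\zeta]$. So near $\xi$ the restriction is, up to a twist, the tensor product of $c^r\boxtimes N$ with the structure sheaf of $\mathfrak p^2\times\mathfrak l$.

The second factor is a factorization of $\langle[z,x']-x',y'\rangle$, where primes denote components in $\mathfrak l^\perp$. This function is critical at $\xi$, so the Koszul model of that factor has zero differential there. The first factor also has a nonzero fibre. Hence $H\ne0$.

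The element $2sz-a$ anticommutes with $z$. Since $k_s\ne0$, it acts on $H$ by zero. Thus $z=as/2$ on $H$, and $a=\pm2k_s$.

**Step 3: $a$ is a universal multiple of $\delta$.** There are maps of dg $\mathbb C[Q]$-algebras
$$S\longleftarrow\tau_{\le0}\operatorname{End}(c)\otimes S\longrightarrow A,$$
and the first is a quasi-isomorphism. So we may regard $S\to A\to\mathsf C$ as a triangle of dg modules over $S\otimes_{\mathbb C[Q]}S$. For such a module $M$, put
$$E(M)=\big(M[[r]]\otimes\operatorname{End}\mathbb C^{1|1},\ d+[x\psi-ry\psi^*,-]\big).$$
This functor preserves quasi-isomorphisms. The coefficients of positive powers of $r$ in the differential of $c^r$ have negative degree, so they map to zero in $S$. Hence $E(A)$ computes $\operatorname{End}J$. Also $H^*E(S)^{\mathbb T_0}=\mathbb C[z,r]$.

Let $X,Y,Z$ be the sums of left and right multiplication by $x,y,z$. Let $X',Y'$ be the differences, and let $\epsilon$ be the parity operator of $\mathbb C^{1|1}$. The elements
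$$\epsilon,\qquad\psi\epsilon,\qquad-r\psi^*\epsilon,\qquad-\tfrac r2(\psi\psi^*-\psi^*\psi)\epsilon$$
span, with coefficients in $M[[r]]$, a subcomplex $E_0(M)$. Name them $1,\eta_x,\eta_y,\eta_x\eta_y$. The Clifford relations show that the differential is
$$d+X\eta_x+Y\eta_y-\tfrac r2\big(Y'\partial_{\eta_x}+X'\partial_{\eta_y}\big).$$
Let $E_1(M)$ be the homotopy fibre of $Z$ on $E_0(M)$. Modulo $r$, it is the Koszul complex computing $\operatorname{Hom}_{S\otimes S}(Ss,M)$.

Filter $E_0(\mathsf C)$ by giving $\eta_x,\eta_y,r$ the filtration degrees $1,1,2$. The first page is $Ss[[r]]\otimes\bigwedge[\eta_x,\eta_y]$.

* In degree $1$ and charge zero, it is spanned by $x\eta_x$ and $y\eta_y$. Since $X$ and $Y$ kill $s$, the element $s$ lifts to a class $\hat s$.
* In degree $2$ and the charge of $z$, it is spanned by $z$, $r$ and $\eta_x\eta_y$. The last is not a cycle. So $Z\hat s$ is a combination of $z\hat s$ and $r\hat s$.

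The classes $z\hat s$ and $r\hat s$ have independent images in $\mathbb H/\mathbb C[z,r]$. By Step 1, $Z\hat s$ maps to zero there. Hence $Z\hat s=0$, and $\hat s$ lifts to $H^0E_1(\mathsf C)$.

Consider the boundary of this lift in $H^1E_1(S)$. Reduction modulo $r$ identifies that space with $\operatorname{Ext}^3_{S\otimes S}(Ss,S)=\mathbb C$, and sends the boundary to $\delta$. The inclusion $E_0\subset E$ induces a map $H^1E_1(S)\to\mathbb C[z,r]/(2z)$, which sends the boundary to $sz+zs=ar$. Neither map depends on $G$ or $c$. So $a$ is a universal multiple of $\delta$.

By (4), $\pm2k_s=a$ is a universal multiple of $\gamma_s$. The multiple is nonzero because $k_s\ne0$. ∎

**Proof of Theorem A.** By Theorem 5.2, it remains to identify $\operatorname{End}I$. Both $\gamma$ and $k$ are conjugation invariant. So the signs in Proposition 7.1 can be removed by twisting $SW$ by a character of $W$. Rescaling $z$ multiplies $\gamma$ by an arbitrary nonzero constant. Proposition 6.1 and Lemma 6.2 now give $\operatorname{End}I\simeq\mathsf A(W,k)$. ∎

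*A check for $SL_2$.* The object induced from the skyscraper at $0\in\mathfrak t^3$ is the direct image of $\mathcal O(2)$ from $G\times_B\mathfrak n^3$. By Borel–Weil–Bott, the adjoint representation occurs $1+3+3+0+3+3+1=14$ times in its minimal resolution. This equals $\dim H^*\mathsf H$, whereas $\partial=0$ would give $16$.

## 8. Proof of Corollary B

The category $\mathbb S(m)_w$ is the part of $\mathbb S_{SL_m\times\mathbb C^*}$ on which the centre of $SL_m$ acts by $w\bmod m$. There is exactly one cuspidal datum with this central character [L1, §10]. Its Levi subgroup has $n$ blocks of size $m/n$, and $W=\mathfrak S_n$. All reflections are conjugate, so rescaling $z$ makes $k=1$. This proves parts 1 and 3.

**Part 2.** Let $\mathfrak u$ be the nilradical of $\mathfrak b$. The object of [PT1] is $\mathcal E_{m,w}=\mathcal O_{\mathbb C^2}\boxtimes\mathcal E'$. Here $\mathcal E'\in\mathbb S_{SL_m}$ is the direct image of a line bundle from the derived zero locus of $[x,y]\in[\mathfrak u,\mathfrak u]$ on $\mathfrak u^2/B$.

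By Theorem A, $\mathcal E'$ is a sum of shifts of one simple cuspidal. For regular nilpotent $x$ the flag is unique, and $\operatorname{ad}x:\mathfrak u\to[\mathfrak u,\mathfrak u]$ is onto. So on this open set $\mathcal E'$ is a line bundle on an irreducible variety. Hence the sum has exactly one term.

**The $\mathbb Z/2$-graded categories.** The diagonal factorization $\Gamma$ is generated by the objects $I\boxtimes I^\vee$. This remains true after reducing the grading modulo $2$. Convolving with any $\mathbb Z/2$-graded factorization $F$ shows that $F$ lies in the localizing subcategory generated by $I$. Since $F$ is compact, it lies in the thick subcategory generated by $I$. So the idempotent completion is again $\operatorname{Perf}\mathsf A$.

**Part 4.** The orbifold category is $\operatorname{Perf}SW$. For $n\le2$ the class (3) vanishes, so $\mathsf A$ is formal.

Let $n\ge3$, $\alpha=e_1-e_2$ and $\beta=e_2-e_3$. The cycle $s_\alpha s_\beta$ has three factorizations into reflections. They correspond to the pairs $(\alpha,\beta)$, $(\beta,\alpha+\beta)$ and $(\alpha+\beta,\alpha)$. So its coefficient in $(\sum\theta_s)^2$ is
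$$(1-1-1)\,\Delta_{s_\alpha}\Delta_{s_\beta}\ne0 .$$
Thus $[m_6]\ne0$.

Consider the following property of a dg algebra: *every derivation of $HH^{\rm even}$ modulo its nilradical is induced by the bracket with an odd class.* It is Morita invariant [K2]. It holds for $SW$, because $W$ acts freely on $V$ in codimension one, so derivations of $S^W$ lift to invariant vector fields.

For $\mathsf A$, the map $HH^{\rm even}(\mathsf A)\to S^W$ is onto, since $R$ already surjects onto $S^W$ by traces of monomials. Its kernel is nilpotent, since $HH^i(SW)=0$ for $i>3n$.

Suppose that an odd cocycle $(u_1,u_3,u_5,\dots)$ induces the Euler derivation of $S^W$. Then $u_1$ is the Euler derivation of $SW$, up to an inner derivation. The cocycle equation in arity six says that $[u_1,m_6]$ is a coboundary. But its class is $-6[m_6]\ne0$. So the property fails for $\mathsf A$, and the categories are inequivalent. This argument applies to both gradings. ∎
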